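\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[width=15cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{Ground State Fluctuations for Mixed Spherical\\ Spin Glasses in the 1RSB Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limit law of the ground state energy for every mixed spherical spin glass without external field which is one-step replica symmetry breaking (1RSB) at zero temperature and is not marginal. The fluctuations are of order one. They are the sum of a Gumbel variable and an independent Gaussian variable, and the latter vanishes exactly when there is no two-spin interaction. More generally, the heights of the highest local maxima converge to a randomly shifted Poisson process. The main step shows that, up to Poisson noise, the number of local maxima in a shrinking energy window is equivalent to an explicit function of the two-spin couplings. Among models with higher-order interactions, a limit law was previously known only for the pure ones.
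\end{abstract}

\begin{itemize}
\item \textbf{Keywords and Phrases:} Spherical Spin Glasses, Ground State, Extremal Process, Kac-Rice Formula, Stein-Malliavin Method.
\item \textbf{AMS Classification:} 82D30, 60G70, 60G60, 60F05, 60B20.
\end{itemize}

\section{Introduction and Background}

Let $S^{N-1}$ be the unit sphere of $\R^N$. The Hamiltonian of the spherical mixed $p$-spin model is
$$H_N(x)=\sqrt N\sum_{p\ge2}\gamma_p\sum_{i_1,\dots,i_p=1}^N g_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p},$$
where $\gamma_p\ge0$ and the $g_{i_1\dots i_p}$ are independent standard Gaussian variables. It is an isotropic Gaussian field with covariance
$$\E[H_N(x)H_N(x')]=N\xi(\langle x,x'\rangle),\qquad \xi(q)=\sum_{p\ge2}\gamma_p^2q^p,$$
and as usual we assume $\xi(2)<\infty$. The model is \emph{pure} if only one $\gamma_p$ is nonzero, and \emph{mixed} if at least two are. Its ground state energy is $\max_{S^{N-1}}H_N$.

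The limit of $\max H_N/N$ is given, for every $\xi$, by a variational formula (\cite{CS}, \cite{JT}). Much less is known about the fluctuations. For even mixtures it was proved in \cite{CS} that they are Gaussian of order $\sqrt N$ when an external field is added, and that without a field the variance is $o(N)$. Without a field, the limit law is known in two cases. If $\xi(q)=q^2$, the ground state is a multiple of the top eigenvalue of a GOE matrix and has Tracy-Widom fluctuations of order $N^{1/3}$. If $\xi(q)=q^p$ with $p\ge3$, Subag and Zeitouni \cite{SZ}, building on the moment computations of \cite{ABC} and \cite{Su}, proved that the extremal critical values converge to a Poisson process, so that the fluctuations are Gumbel of order one.

For mixed models, the mean number of critical points was computed in \cite{AB}. Its second moment near the ground state was matched with the squared mean, at exponential scale, for mixtures close to a pure model \cite{BSZ}. Huang and Sellke \cite{HS} reached the strictly 1RSB models, again at exponential scale, by a truncated second moment argument; see also the survey \cite{Su26}. To our knowledge, the limit law of the ground state was not known for any mixed model without a field.

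There are two obstacles. First, the second moment of the number of maxima of given energy matches the squared mean only for special mixtures (see the discussion in \cite{BS}). Second, if $\gamma_2>0$ the Hessians at orthogonal points remain correlated, and no asymptotic independence can be expected.

We overcome the second obstacle with an idea from nodal geometry. In \cite{MRW}, and in \cite{To} for shrinking spherical caps, the nodal length of a random spherical harmonic is shown to be equivalent in $L^2$ to an explicit statistic, the sample trispectrum. The proof consists of three computations: the second moment of the Kac-Rice functional, that of the statistic, and their mixed moment. The limit law is then read off from the statistic by the Stein-Malliavin method. Here we apply the same scheme to the number of local maxima with $H_N/N$ in a window of width $1/N$. The part of the trispectrum is played by a ratio of two characteristic polynomials of the two-spin coupling matrix. The scheme is also close to the small subgraph conditioning method (\cite{RW}, \cite{Ja}). Log-determinant fluctuations of a similar form are familiar from the high temperature phase of the two-spin model (\cite{ALR}, \cite{BL}).

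\section{Main Results}

Throughout the paper the model is mixed, and we write
$$\xi_0=\xi(1),\qquad \xi_1=\xi'(1),\qquad \xi_2=\xi''(1),\qquad \nu=\xi''(0)=2\gamma_2^2 .$$
Since $\xi_0/\xi_1<1/2$, there is a unique $z>0$ for which the function
\begin{equation}\label{Xi}
\Xi(q)=\xi_1\int_0^q\frac{u\,du}{1+z(1-u)}
\end{equation}
satisfies $\Xi(1)=\xi_0$. Then $\Xi-\xi$ and its derivative vanish at $0$ and at $1$. The model is 1RSB at zero temperature precisely when $\Xi\ge\xi$ on $[0,1]$ (see \cite{CS}, \cite{JT}, \cite{AC}). We assume that this inequality is not marginal: for some $c>0$,
\begin{equation}\label{A}
\Xi(q)-\xi(q)\ge c\,q^2(1-q)^2,\qquad q\in[0,1].
\end{equation}
For example, (\ref{A}) holds for all the $2+3$ and $3+4$ spin models (Section \ref{Sfurther}). Set
\begin{equation}\label{param}
w=\frac1{\sqrt{(1+z)\xi_1}},\quad \beta=zw,\quad t=\sqrt\nu\,w,\quad s=\sqrt\nu\,(w+\beta),\quad v=\sqrt{\xi_2}\,w .
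\end{equation}
We have $\Xi''(0)=(w+\beta)^{-2}$ and $\Xi''(1)=w^{-2}$, so (\ref{A}) gives $t\le s<1$ and $v<1$. Let $\iota=1/2$ if $\xi$ is even and $\iota=1$ otherwise. The constants in our results are
\begin{gather*}
E_*=\beta\xi_0+w\xi_1,\qquad m_N=NE_*-\frac{\log N}{2\beta},\qquad c_*=\frac{\iota}{\sqrt{\pi((2+z)\xi_0-\xi_1)}},\\
\sigma^2=\frac12\log\frac{(1-st)^2}{(1-s^2)(1-t^2)}=\sum_{n\ge1}\frac{(s^n-t^n)^2}{2n}.
\end{gather*}
The two-spin part of $H_N$ equals $\frac12N\sqrt\nu\,\langle x,Jx\rangle$, where $J_{ij}=(g_{ij}+g_{ji})/\sqrt{2N}$ is a GOE matrix. We define
\begin{equation}\label{ZN}
Z_N=\frac12\log\bigg|\frac{\det((1+t^2)I-tJ)}{\det((1+s^2)I-sJ)}\bigg|+\frac N4(s^2-t^2)+\frac14\log\frac{1-s^2}{1-t^2}.
\end{equation}

\begin{thm}\label{Tground}
Assume (\ref{A}). Then, as $N\to\infty$,
$$\Big(\beta\big(\max_{S^{N-1}}H_N-m_N\big),\,Z_N\Big)\to_d\Big(G+Z-\frac{\sigma^2}2+\log\frac{c_*}\beta,\,Z\Big),$$
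where $Z\sim\mathcal N(0,\sigma^2)$, $P(G\le a)=\exp(-e^{-a})$, and $G$ and $Z$ are independent.
\end{thm}

This is a consequence of a limit theorem for all the high local maxima. Call $H_N(x)-m_N$ the \emph{height} of $x$, and let
$$\cP_N=\iota\sum_{x\text{ local maximum}}\delta_{H_N(x)-m_N},\qquad \mu(da)=c_*e^{-\beta a}\,da .$$
When $\xi$ is even, the factor $\iota$ counts each antipodal pair of maxima once.

\begin{thm}\label{Tprocess}
Assume (\ref{A}). Then $(\cP_N,Z_N)\to_d(\cP,Z)$ for the vague topology, where $Z\sim\mathcal N(0,\sigma^2)$ and, conditionally on $Z$, $\cP$ is a Poisson process with intensity $e^{Z-\sigma^2/2}\mu$.
\end{thm}

\subsection{Comparison with the pure models}
\begin{itemize}
\item If $\gamma_2=0$, then $s=t=0$ and $Z_N=0$. The limit is a Poisson process, as for the pure models in \cite{SZ}, although here the untruncated second moment is in general of no use.
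\item If $\gamma_2>0$, then $\sigma^2>0$ and the limit is neither Poisson nor Gumbel. The two-spin couplings move all the high maxima by the same random amount. To first order in $J$, this amount is the spherical average of the two-spin part of $H_N$; the whole shift involves Wiener chaoses of every order.
\item The variance $\sigma^2$ diverges as $s\uparrow1$, which is one of the ways in which (\ref{A}) fails. We make no claim about marginal mixtures or about higher orders of symmetry breaking.
\end{itemize}

\subsection{Plan of the paper}
Section \ref{Sideas} reduces the theorems to four propositions. Section \ref{Saux} contains the estimates on determinants, and Section \ref{Sproofs} the proofs. Section \ref{Sfurther} gives a sufficient condition for (\ref{A}). The results quoted from the literature are stated as (T1)--(T5) in Section \ref{Stools}.

\subsection{Some conventions}
Constants $c,C>0$ do not depend on $N$. We write $o_P(1)$ for a term tending to zero in probability, and ``w.h.p.'' for ``with probability tending to one''. We put $h=H_N/N$, denote by $\nabla$ the Euclidean gradient, and set
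$$R(x)=\langle x,\nabla h(x)\rangle,\qquad M(x)=w\big(R(x)I-\nabla^2h(x)|_{x^\perp}\big).$$
Thus the spherical Hessian of $h$ is $-M(x)/w$. A \emph{GOE block} is a centred Gaussian symmetric matrix of size $N$, $N-1$ or $N-2$ with $\E[W_{ij}W_{kl}]=(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})/N$. Two jointly Gaussian blocks have \emph{correlation} $\rho$ if their cross-covariance is $\rho$ times this expression.

The vector $(h(x),R(x))$ has covariance $\Sigma/N$, where
$$\Sigma=\begin{pmatrix}\xi_0&\xi_1\\ \xi_1&\xi_1+\xi_2\end{pmatrix}$$
is invertible because the model is mixed. With $R_*=(1+v^2)/w$, the definitions give
\begin{equation}\label{id1}
(E_*,R_*)^T=\Sigma\,(\beta,w)^T,\qquad st=\nu/\xi_1,\qquad s+t=\sqrt\nu\,(\beta+2w).
\end{equation}
The equation $\Xi(1)=\xi_0$ reads $z^2\xi_0/\xi_1=(1+z)\log(1+z)-z$, whence
\begin{equation}\label{id2}
(\beta,w)\,\Sigma\,(\beta,w)^T=1+\log(1+z)+v^2=\log(e/\xi_1)-2\log w+v^2 .
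\end{equation}

\section{On the proof of the main results}\label{Sideas}

From now on (\ref{A}) is in force. We replace $Z_N$ by its regularized version (\ref{Zreg}), which agrees with (\ref{ZN}) w.h.p., and we put
$$\Lambda_N=\exp(Z_N-\sigma^2/2).$$
In this section $f$ denotes a bounded measurable function $f\ge0$ with compact support.

\begin{prop}\label{Pmean}
As $N\to\infty$, $\E\,\cP_N(f)\to\mu(f)$. Moreover $\E\,\cP_N([K,\infty))\le Ce^{-\beta K}$ for all $K\ge0$ and all large $N$.
\end{prop}

Before computing second moments we discard the maxima that have high neighbours, as in \cite{HS}. Let $c_0=\frac12\min\{(1-s)^2,(1-v)^2\}$ and $0<\eps<1$. A local maximum $x$ is \emph{$\eps$-good} if
\begin{itemize}
\item[(G1)] $|R(x)-R_*|\le\eps$, $M(x)\succeq c_0I$ and $|N^{-1}\tr M(x)^{-1}-1|\le\eps$;
\item[(G2)] $|\langle x,x'\rangle|\le\eps$ for every local maximum $x'$ with $H_N(x')\ge NE_*-\sqrt N$, other than $x$ itself (and other than $-x$, if $\xi$ is even).
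\end{itemize}
Let $\cP_N^\eps$ be defined as $\cP_N$, using only the $\eps$-good maxima.

\begin{prop}\label{Pgood}
For every $\eps\in(0,1)$, $\E[\cP_N(f)-\cP_N^\eps(f)]\to0$.
\end{prop}

The core of the argument is the following set of three second moments.

\begin{prop}\label{Pthree}
We have $Z_N\to_d\mathcal N(0,\sigma^2)$ and $\E\Lambda_N\to1$. If $\eps$ is small enough, depending only on $\xi$, then
\begin{align}
\lim_N\E[\Lambda_N^2]&=e^{\sigma^2},\label{three1}\\
\liminf_N\E[\cP_N^\eps(f)\Lambda_N]&\ge e^{\sigma^2}\mu(f),\label{three2}\\
\limsup_N\E[\cP_N^\eps(f)^2]&\le e^{\sigma^2}\mu(f)^2+\mu(f^2).\label{three3}
\end{align}
\end{prop}

When we expand $\E[(\cP_N^\eps(f)-\Lambda_N\mu(f))^2]$, the three terms containing $e^{\sigma^2}$ cancel. Together with Proposition \ref{Pgood}, this gives the equivalence between the count and the statistic.

\begin{cor}\label{Cequiv}
The sequence $\cP_N(f)$ is uniformly integrable, and
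$$\limsup_N\E\big|\cP_N(f)-\Lambda_N\,\mu(f)\big|\le\mu(f^2)^{1/2}.$$
\end{cor}

To identify the remaining noise as Poisson we perturb the disorder. This device comes from \cite{SZ}, and rests on ideas of \cite{Li} and \cite{BiL}. Let $H_N'$ be an independent copy of $H_N$ and, for fixed $T>0$, let
$$H_N^T=\sqrt{1-T/N}\,H_N+\sqrt{T/N}\,H_N',$$
which has the law of $H_N$.

\begin{prop}\label{Pnoise}
Let $x_1,\dots,x_n$ be the local maxima of $H_N$ whose heights $a_1,\dots,a_n$ lie in a fixed compact interval (one from each antipodal pair, if $\xi$ is even). On an enlarged probability space there are i.i.d.\ variables $\Delta_i\sim\mathcal N(-\beta T\xi_0/2,\,T\xi_0)$, independent of $H_N$, with the following property. W.h.p.\ $H_N^T$ has local maxima $x_1^T,\dots,x_n^T$, no two of them equal or antipodal, and
$$\max_{i\le n}\big|H_N^T(x_i^T)-m_N-a_i-\Delta_i\big|=o_P(1).$$
\end{prop}

\section{Auxiliary functions}\label{Saux}

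Fix a smooth concave function $\ell:\R\to\R$ such that $\ell=\log$ on $[c_0,\infty)$, $\ell\ge\log$ on $(0,\infty)$, and $\ell$ is affine on $(-\infty,0]$. For a symmetric matrix $A$, $u\in[0,1)$ and $\theta\in\R$, let $B_u(A,\theta)=(1+u^2+\theta)I-uA$, and define
\begin{align*}
X_u(A)&=\tr\ell(B_u(A,0))-Nu^2/2,\\
D_u(A,\theta)&=e^{-Nu^2/2-N\theta}\det B_u(A,\theta)\,1_{\{B_u(A,\theta)\succ0\}}.
\end{align*}
If $u\in\{s,t,v\}$ and the largest eigenvalue of $A$ is at most $2+c$, with $c$ small, then $B_u(A,0)\succeq c_0I$ and $X_u(A)=\log D_u(A,0)$. The regularized version of (\ref{ZN}) is $Z_N=Z_N(J)$, where
\begin{equation}\label{Zreg}
Z_N(A)=\frac12\big(X_t(A)-X_s(A)\big)+\frac14\log\frac{1-s^2}{1-t^2}.
\end{equation}
Let $U_n$ be the orthonormal polynomials of the semicircle law on $[-2,2]$. On this interval
\begin{equation}\label{cheb}
(1+u^2-u\lambda)^{-1}=\sum_{n\ge0}u^nU_n(\lambda).
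\end{equation}
Hence the logarithm, the inverse and the inverse square of $1+u^2-u\lambda$ have semicircle averages $u^2/2$, $1$ and $(1-u^2)^{-1}$, respectively.

Conditioning will alter one row and one column of a GOE block. A \emph{bordered block with parameters $(\bar d,\alpha)$} is a matrix
$$\hat W=\begin{pmatrix}d&k^T\\ k&W\end{pmatrix},$$
where $W$ is a GOE block, $k$ is independent of $W$ with i.i.d.\ $\mathcal N(0,\alpha/N)$ coordinates, and $d$ is Gaussian with mean $\bar d$ and variance $O(1/N)$.

\begin{lem}\label{Lschur}
Let $u\in[0,1)$ and $\theta\to0$. Suppose that the parameters of $\hat W$ converge to $(\bar d,\alpha)$, and that $S_u:=1+u^2-u\bar d-u^2\alpha$ is positive. Then w.h.p.\ $B_u(\hat W,\theta)\succ0$, and $D_u(\hat W,\theta)/D_u(W,\theta)\to S_u$ in probability.
\end{lem}

\begin{proof}
By (T4), w.h.p.\ $B:=B_u(W,\theta)\succeq\frac12(1-u)^2I$, and $N^{-1}\tr B^{-1}\to1$ in probability. Since $k$ is independent of $B$, we get $k^TB^{-1}k\to\alpha$. So the Schur complement $1+u^2+\theta-ud-u^2k^TB^{-1}k$ tends to $S_u$.
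\end{proof}

\begin{lem}\label{Lclt}
Let $W_1,\dots,W_m$ be jointly Gaussian GOE blocks of the same size, not necessarily distinct, whose correlations converge to $\rho_{ij}$, and let $u_i\in\{s,t,v\}$. Then $(X_{u_i}(W_i))_{i\le m}$ converges in law, together with all exponential moments, to a Gaussian vector with means $\frac12\log(1-u_i^2)$ and covariances $-2\log(1-\rho_{ij}u_iu_j)$.
\end{lem}

\begin{proof}
If $\phi'$ is bounded, $\tr\phi(W)$ is a $\sqrt2\|\phi'\|_\infty$-Lipschitz function of standard Gaussian variables. Hence the centred variables are uniformly sub-Gaussian, which takes care of the exponential moments. For blocks of size $N$ the limit of the mean is given by (T4). By Lemma \ref{Lschur} with $(\bar d,\alpha)=(0,1)$, removing a row and a column changes $X_u$ by $o_P(1)$. The variances are bounded, so this does not change the limit of the mean.

For the fluctuations we use (T5). Put $\phi_i(\lambda)=\ell(1+u_i^2-u_i\lambda)$, and $W_j^\tau=\tau W_j+\sqrt{1-\tau^2}\,W_j'$, where $W_j'$ is an independent GOE block. Then
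$$\Gamma_{ij}=(2\rho_{ij}+o(1))\int_0^1\E'\Big[\frac1N\tr\big(\phi_i'(W_i)\,\phi_j'(W_j^\tau)\big)\Big]d\tau .$$
The correlation of $W_i$ and $W_j^\tau$ tends to $\tau\rho_{ij}$. By (\ref{cheb}), $\phi_i'=-\sum_nu_i^{n+1}U_n$ on $[-2,2]$. By (T4), the normalized trace therefore tends in probability to $u_iu_j/(1-\tau\rho_{ij}u_iu_j)$. It is also bounded, so $\Gamma_{ij}\to-2\log(1-\rho_{ij}u_iu_j)$ in $L^2$.
\end{proof}

\begin{lem}\label{Ldet}
\emph{(i)} If $W$ is a GOE block and $b\in\R$ is fixed, then
$$\log D_v(W,wb/\sqrt N)=X_v(W)-\frac{w^2b^2}{2(1-v^2)}+o_P(1).$$
\emph{(ii)} If $A$ is a GOE block, or a bordered block with bounded parameters, then for every $m\ge1$ and every $\theta\in\R$ we have $\E[D_v(A,\theta)^m]\le C_me^{C_m\theta^2}$.
\end{lem}

\begin{proof}
Let $Y=\tr\ell'(B_v(W,0))-N$. Its mean is bounded, by (T4) and, for the smaller sizes, by interlacing ($\ell'$ is monotone and bounded). It is uniformly sub-Gaussian, as in the previous proof. For $\theta=wb/\sqrt N$, Taylor's formula gives w.h.p.
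$$\log D_v(W,\theta)=X_v(W)+\theta Y-\tfrac12\theta^2\tr B_v(W,0)^{-2}+O(N|\theta|^3),$$
and (i) follows.

For (ii), let $A=\hat W$ be bordered. The map $B\mapsto\tr\ell(B)$ is concave, with gradient $\ell'(B)$. We bound it by its tangent at $B_v(0\oplus W,0)$, and use $\log\le\ell$. This gives
$$\log D_v(\hat W,\theta)\le X_v(W)+\theta Y+C(1+|\theta|+|d|+|k|).$$
The variables $X_v(W)$, $Y$, $d$ and $|k|$ have bounded means and are uniformly sub-Gaussian, so H\"older's inequality concludes. Without a border the proof is the same.
\end{proof}

In particular, the two lemmas above give
\begin{equation}\label{Dbar}
\E\,D_v(W,wb/\sqrt N)\to\bar D(b):=\frac1{\sqrt{1-v^2}}\exp\Big(-\frac{w^2b^2}{2(1-v^2)}\Big).
\end{equation}

\section{Proof of the main results}\label{Sproofs}

\subsection{Proof of Theorems \ref{Tground} and \ref{Tprocess}}

\begin{proof}[Proof of Theorem \ref{Tprocess} assuming Propositions \ref{Pmean}--\ref{Pthree} and \ref{Pnoise}]
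Let $\psi\ge0$ be continuous with compact support, and let $\chi$ be Lipschitz with $|\chi|\le1$. It is enough to prove that
\begin{equation}\label{laplace}
\E\big[\chi(Z_N)e^{-\cP_N(\psi)}\big]-\E\big[\chi(Z_N)e^{-\Lambda_N\mu(1-e^{-\psi})}\big]\to0 .
\end{equation}
Fix $T>0$ and a compact interval $I$, and use the notation of Proposition \ref{Pnoise}. Write $P_Tf(a)=\E f(a+\Delta_1)$. Since $\E e^{\beta\Delta_1}=1$, we have $\mu(P_Tf)=\mu(f)$. Let $(\cP_N^T,Z_N^T)$ be built from $H_N^T$; it has the law of $(\cP_N,Z_N)$. The correlation of the two matrices $J$ tends to one, so $Z_N^T-Z_N=o_P(1)$ by Lemma \ref{Lclt}.

Put $V=\sum_{i\le n}\psi(a_i+\Delta_i)$. The number $n=\cP_N(I)$ is uniformly integrable, hence so is $V$. Proposition \ref{Pnoise} gives $\cP_N^T(\psi)\ge V-o_P(1)$, and therefore $\E(V-\cP_N^T(\psi))_+\to0$. By Proposition \ref{Pmean}, $\E\,\cP_N^T(\psi)\to\mu(\psi)$ and $\E V\to\mu(1_IP_T\psi)$. It follows that
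$$\limsup_N\E|\cP_N^T(\psi)-V|\le\mu(1_{I^c}P_T\psi).$$
Next let $f_T=P_T(1-e^{-\psi})$. Then $\E[e^{-V}\mid H_N]=\prod_{i\le n}(1-f_T(a_i))$, which differs from $\exp(-\cP_N(1_If_T))$ by at most $\cP_N(1_If_T^2)$. Corollary \ref{Cequiv} allows us to replace $\cP_N(1_If_T)$ by $\Lambda_N\mu(1_If_T)$. Since $\mu(f_T)=\mu(1-e^{-\psi})$, the upper limit of the absolute value of (\ref{laplace}) is at most
$$\mu(1_{I^c}P_T\psi)+\mu(f_T^2)+\mu(f_T^2)^{1/2}+\mu(1_{I^c}f_T).$$
The first and last terms vanish as $I\uparrow\R$. Finally, $\|f_T\|_\infty\le C/\sqrt T$, so that $\mu(f_T^2)\le C\mu(1-e^{-\psi})/\sqrt T\to0$ as $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tground}]
The event $\{\max H_N-m_N\le a\}$ is the event $\{\cP_N((a,\infty))=0\}$. By the second part of Proposition \ref{Pmean}, no point escapes to $+\infty$. So $(\max H_N-m_N,Z_N)$ converges in law to $(a_{\max},Z)$, where $a_{\max}$ is the top point of $\cP$. It remains to note that
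$$P(a_{\max}\le a\mid Z)=\exp\Big(-\frac{c_*}\beta\,e^{Z-\sigma^2/2-\beta a}\Big).\qedhere$$
\end{proof}

\subsection{The one-point function (Proof of Proposition \ref{Pmean})}

Fix $x\in S^{N-1}$. For $a,b\in\R$ put
$$E=\frac{m_N+a}N,\qquad R=R_*+\frac b{\sqrt N},\qquad \delta=\sqrt N\,(E-E_*,R-R_*)^T,$$
and let $\Q=\Q_{a,b}$ be the law of $h$ given $h(x)=E$ and $\nabla h(x)=Rx$. The tangential gradient at $x$ has covariance $\xi_1I/N$. Also $\nabla^2h(x)|_{x^\perp}=\sqrt{\xi_2}\,W$, with $W$ a GOE block. These two objects and $(h(x),R(x))$ are independent. Under $\Q$ we thus have $M(x)=B_v(W,wb/\sqrt N)$, and we write $D=D_v(W,wb/\sqrt N)$.

By (T1), for any rotation invariant measurable function $\Phi(x,h)\ge0$,
\begin{equation}\label{KR1}
\E\sum_{x\text{ local max.}}\Phi(x,h)=\int_{\R^2}\pi_N(a,b)\,\E_\Q[D\,\Phi]\,da\,db,
\end{equation}
where
$$\pi_N=|S^{N-1}|\Big(\frac N{2\pi\xi_1}\Big)^{\frac{N-1}2}\frac{N\,e^{-\frac N2(E,R)\Sigma^{-1}(E,R)^T}}{2\pi\sqrt{\det\Sigma}}\cdot\frac{e^{Nv^2/2+\sqrt Nwb}}{w^{N-1}}\cdot\frac1{N^{3/2}} .$$
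By Stirling's formula, the product of the first two factors is asymptotic to $\sqrt{2\xi_1}\,(e/\xi_1)^{N/2}$. By (\ref{id1}),
$$\frac N2(E,R)\Sigma^{-1}(E,R)^T=\frac N2(\beta,w)\Sigma(\beta,w)^T+\beta a-\frac12\log N+\sqrt Nwb+\frac12\delta^T\Sigma^{-1}\delta .$$
The exponentially large terms cancel by (\ref{id2}), and we are left with
\begin{equation}\label{piN}
\pi_N(a,b)=C_N\,e^{-\beta a-\frac12\delta^T\Sigma^{-1}\delta},\qquad C_N\to C_*=\frac{w\sqrt{2\xi_1}}{2\pi\sqrt{\det\Sigma}} .
\end{equation}
In particular $\pi_N\le Ce^{-\beta a-cb^2}$. Since $\E_\Q D\le Ce^{Cb^2/N}$ by Lemma \ref{Ldet}(ii), this proves the second claim of the proposition, and it provides the domination for the first.

For fixed $(a,b)$ we have $\delta\to(0,b)^T$, so
$$\pi_N\to\pi_\infty(a,b)=C_*\exp\Big(-\beta a-\frac{\xi_0b^2}{2\det\Sigma}\Big).$$
A direct computation gives $\xi_0(1-v^2)+w^2\det\Sigma=((2+z)\xi_0-\xi_1)/(1+z)$, which shows in passing that the right-hand side is positive. Hence
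\begin{equation}\label{cstar}
\iota\int_\R\pi_\infty(a,b)\bar D(b)\,db=c_*e^{-\beta a},
\end{equation}
and the first claim follows from (\ref{Dbar}). \qed

\subsection{Isolation of the high maxima (Proof of Proposition \ref{Pgood})}

By (\ref{KR1}), Lemma \ref{Ldet}(ii), the Cauchy-Schwarz inequality and dominated convergence, it suffices to prove that (G1) and (G2) hold w.h.p.\ under $\Q_{a,b}$, for fixed $(a,b)$. Condition (G1) follows from (T4).

For (G2), write $q=\langle x,x'\rangle$. Under $\Q$ the field has the law of $h^0+\bar h$, where
\begin{align*}
h^0(x')&=h(x')-(\xi(q),q\xi'(q))\,\Sigma^{-1}(h(x),R(x))^T-\frac{\xi'(q)}{\xi_1}\langle x'-qx,\nabla h(x)\rangle,\\
\bar h(x')&=(\xi(q),q\xi'(q))\,\Sigma^{-1}(E,R)^T=\beta\xi(q)+wq\xi'(q)+o(1).
\end{align*}
In particular the derivative bounds (T2) also hold under $\Q$. Together with $M(x)\succeq c_0I$, they show that for some fixed $\eps_0>0$ there is w.h.p.\ no critical point $x'\ne x$ with $q>1-\eps_0$. For the other overlaps we use the band estimate of \cite{HS}. We give the computation, since we need a strict inequality and both signs of $q$.

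\begin{lem}\label{Lband}
Fix $q\in(-1,1)$ and put $\bar q=|q|$. Under $\Q$,
$$\max_{\langle x,x'\rangle=q}h(x')\le E_*-\frac\beta2\big(\Xi(\bar q)-\xi(\bar q)\big)-\beta\big(\xi(\bar q)-\xi(q)\big)+o_P(1).$$
\end{lem}

\begin{proof}
Write $x'=qx+\sqrt{1-q^2}\,y$, with $y$ in the unit sphere of $x^\perp$. As a function of $y$, the field $h^0$ is the sum of a random constant of size $O(N^{-1/2})$ and a field with covariance $\zeta(\langle y,y'\rangle)/N$, where
$$\zeta(\tau)=\xi\big(q^2+(1-q^2)\tau\big)-\xi(q^2)-\frac{\xi'(q)^2}{\xi_1}(1-q^2)\tau .$$
The Taylor coefficients of $\zeta$ are nonnegative; for the linear one this is the Cauchy-Schwarz inequality.

Let $\phi(u)=w+\beta(1-u)$. We apply (T3) to $\zeta$ with the concave test function
$$\varphi(\tau)=\frac{\phi(\max\{u,\bar q\})}{1-q^2},\qquad u=q^2+(1-q^2)\tau .$$
After changing variables from $\tau$ to $u$, we find that $2\max_yh^0$ is at most $o_P(1)$ plus
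$$F=\Big(\xi'(\bar q)-\frac{\xi'(q)^2}{\xi_1}\Big)\phi(\bar q)+\frac{\bar q(1-\bar q)}{\phi(\bar q)}+\int_{\bar q}^1\Big(\xi''\phi+\frac1\phi\Big)du .$$
Integration by parts gives $\int_{\bar q}^1\xi''\phi=E_*-\xi'(\bar q)\phi(\bar q)-\beta\xi(\bar q)$. By (\ref{Xi}) we have $1/\phi=\beta\,\Xi'+w\xi_1$, so $\int_{\bar q}^11/\phi=E_*-\beta\,\Xi(\bar q)-w\xi_1\bar q$. Therefore
\begin{align*}
F+2\big(\beta\xi(q)+wq\xi'(q)\big)-2E_*={}&2\beta\xi(q)-\beta\xi(\bar q)-\beta\,\Xi(\bar q)\\
&+\Big[2wq\xi'(q)-\frac{\xi'(q)^2\phi(\bar q)}{\xi_1}+\frac{\bar q(1-\bar q)}{\phi(\bar q)}-w\xi_1\bar q\Big].
\end{align*}
Maximizing over the value of $\xi'(q)$, the bracket is at most
$$\frac{\bar q}{\phi(\bar q)}\Big(w^2\xi_1\bar q+1-\bar q-w\xi_1\phi(\bar q)\Big)=\frac{\bar q}{\phi(\bar q)}\Big(\frac{\bar q-1-z(1-\bar q)}{1+z}+1-\bar q\Big)=0 .\qedhere$$
\end{proof}

Suppose that $\xi$ is not even, so that $\xi(-1)<\xi(1)$. By (\ref{A}), the deterministic bound in Lemma \ref{Lband} is at most $E_*-c$, for some $c>0$, on the compact set $[-1,-\eps]\cup[\eps,1-\eps_0]$. By (T2), $h$ is w.h.p.\ $C$-Lipschitz. Applying the lemma to finitely many values of $q$, we obtain that w.h.p.\ $h\le E_*-c/2$ at all points with overlap in this set. This proves (G2). If $\xi$ is even, then $h$ is even and it is enough to consider $q\in[\eps,1-\eps_0]$. \qed

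\subsection{The three second moments (Proof of Proposition \ref{Pthree})}

By Lemma \ref{Lclt}, $Z_N$ converges, with all exponential moments, to a centred Gaussian variable of variance
$$\tfrac14\big(-2\log(1-t^2)-2\log(1-s^2)+4\log(1-st)\big)=\sigma^2 .$$
This proves the first assertions and (\ref{three1}).

\subsubsection{The mixed moment}

Decompose $J$ according to $\R^N=\R x\oplus x^\perp$, with corner $d$, column $k$ and lower block $\tilde J$. Before conditioning,
$$N\Cov(d,h(x))=\sqrt\nu,\qquad N\Cov(d,R(x))=2\sqrt\nu,\qquad N\Cov(k_j,\partial_jh(x))=\sqrt\nu .$$
The block $\tilde J$ has correlation $\sqrt{\nu/\xi_2}=t/v$ with $W$, and $(\tilde J,W)$ is independent of $(d,k,h(x),\nabla h(x))$. By Gaussian regression and (\ref{id1}), under $\Q_{a,b}$ the matrix $J$ is a bordered block whose parameters converge to $(s+t,\,1-st)$. In Lemma \ref{Lschur} we then have
$$S_u=(1-su)(1-tu)>0\qquad\text{for every }u\in[0,1).$$
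Taking $u$ close to $1$, we see that the largest eigenvalue of $J$ is at most $2+o_P(1)$, so the regularization is inactive w.h.p. Taking $u=s$ and $u=t$, we get
$$Z_N(J)=Z_N(\tilde J)+\frac12\log\frac{1-t^2}{1-s^2}+o_P(1).$$
By Lemma \ref{Lclt}, $X_v(W)$ and $Z_N(\tilde J)$ are asymptotically jointly Gaussian, with covariance $\log\frac{1-st}{1-t^2}$. The two logarithms add up to $\sigma^2$. Moreover, $x$ is $\eps$-good w.h.p.\ under $\Q$. By Lemma \ref{Ldet}(i), the nonnegative variable $D\Lambda_N1_{\{x\text{ is }\eps\text{-good}\}}$ thus converges in law to a variable with mean $e^{\sigma^2}\bar D(b)$. Now (\ref{three2}) follows from (\ref{KR1}), (\ref{cstar}) and Fatou's lemma.

\subsubsection{The two-point function}

For large $N$, condition (G2) gives
\begin{equation}\label{pairs}
\cP_N^\eps(f)^2\le\cP_N(f^2)+\iota^2\sum_{(x_1,x_2)}f(a_1)f(a_2).
\end{equation}
The sum runs over the ordered pairs of local maxima, of heights $a_1,a_2$, such that $|R(x_i)-R_*|\le\eps$ and $r=\langle x_1,x_2\rangle\in[-\eps,\eps]$.

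Fix such a pair of points. Let $\tau_1=(x_2-rx_1)/\sqrt{1-r^2}$, define $\tau_2$ symmetrically, and let $U=\{x_1,x_2\}^\perp$. All covariances below are multiplied by $N$, and are obtained by differentiating $\xi(\langle x,x'\rangle)$. Derivatives of $h$ at the two points that involve different numbers of directions from $U$ are independent.

\smallskip
\emph{Densities.} The pairs $(\partial_jh(x_1),\partial_jh(x_2))$, for $j$ running over an orthonormal basis of $U$, are i.i.d.\ with variances $\xi_1$ and covariance $\xi'(r)$. Put $y_i=(h(x_i),R(x_i))^T$, $g_i=\partial_{\tau_i}h(x_i)$ and $\mathbf n=(1,2)^T$. Then $g_i$ has variance $\xi_1$ and is independent of $y_i$, and
\begin{align*}
\Cov(g_1,g_2)&=\omega(r):=(1-r^2)\xi''(r)-r\xi'(r)=\nu+O(r),\\
\Cov(g_1,y_2)&=\sqrt{1-r^2}\,\big(\xi'(r),\ \xi'(r)+r\xi''(r)\big)^T=\nu r\,\mathbf n+O(r^2),\\
\Cov(y_1,y_2)&=\begin{pmatrix}\xi(r)&r\xi'(r)\\ r\xi'(r)&r\xi'(r)+r^2\xi''(r)\end{pmatrix}=\frac{\nu r^2}2\,\mathbf n\mathbf n^T+O(r^3).
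\end{align*}
Since $\nu<\xi_1$, these variables are jointly nondegenerate for small $\eps$. The covariance of $(y_1,y_2)$ given $(g_1,g_2)$ is
$$\Sigma_r=\Sigma\oplus\Sigma+r^2\bigg[\frac\nu2\begin{pmatrix}0&1\\1&0\end{pmatrix}-\nu^2\begin{pmatrix}\xi_1&\nu\\ \nu&\xi_1\end{pmatrix}^{-1}\bigg]\otimes\mathbf n\mathbf n^T+O(r^3).$$
Let $e=(E_1,R_1,E_2,R_2)^T$ correspond to the coordinates $(a_1,b_1,a_2,b_2)$, and let $e_*=(E_*,R_*,E_*,R_*)^T$. We have $\Sigma_0^{-1}e_*=(\beta,w,\beta,w)^T$, and by (\ref{id1})
$$(\beta+2w)^2\Big(\nu-\frac{2\nu^2}{\xi_1+\nu}\Big)=(s+t)^2\,\frac{1-st}{1+st}.$$
Hence
\begin{equation}\label{quad}
e^T(\Sigma_r^{-1}-\Sigma_0^{-1})e=-(s+t)^2\,\frac{1-st}{1+st}\,r^2+O\big(r^2(|r|+|e-e_*|)\big).
\end{equation}

By (T1), the expectation of the sum in (\ref{pairs}) is
\begin{equation}\label{KR2}
\int f(a_1)f(a_2)\,\pi_N(a_1,b_1)\,\pi_N(a_2,b_2)\,K_N\,\E_2[D_1D_2]\;da_1\,da_2\,db_1\,db_2\,dr,
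\end{equation}
taken over $|r|\le\eps$ and $|b_i|\le\eps\sqrt N$. Here $\E_2$ is the expectation given $h(x_i)=E_i$ and $\nabla h(x_i)=R_ix_i$ for $i=1,2$. Further,
$$D_i=D_v(\hat W_i,wb_i/\sqrt N),\qquad \hat W_i=\xi_2^{-1/2}\,\nabla^2h(x_i)|_{x_i^\perp},$$
and
$$K_N=\frac{|S^{N-2}|}{|S^{N-1}|}\,\frac{(1-r^2)^{\frac{N-3}2}}{\big(1-\xi'(r)^2/\xi_1^2\big)^{\frac{N-2}2}}\cdot\frac{\sqrt{\det\Sigma_0/\det\Sigma_r}}{\sqrt{1-\omega(r)^2/\xi_1^2}}\;e^{-\frac N2e^T(\Sigma_r^{-1}-\Sigma_0^{-1})e}.$$
Using (\ref{quad}) and $\xi'(r)/\xi_1=st\,r+O(r^2)$, we obtain
\begin{equation}\label{KN}
K_N=\sqrt{\frac N{2\pi}}\;\frac{1+O(|r|+1/N)}{\sqrt{1-s^2t^2}}\,\exp\Big(-\frac{\kappa Nr^2}2+O\big(Nr^2(|r|+|e-e_*|)\big)\Big),
\end{equation}
where
$$\kappa=1-s^2t^2-(s+t)^2\,\frac{1-st}{1+st}=\frac{(1-st)(1-s^2)(1-t^2)}{1+st}>0 .$$
We choose $\eps$ so small that $K_N\le C\sqrt N\,e^{-\kappa Nr^2/4}$ on the whole domain of integration.

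\smallskip
\emph{Determinants.} Decompose $\hat W_i$ according to $x_i^\perp=\R\tau_i\oplus U$. The lower blocks $W_1,W_2$ are GOE blocks with correlation $\xi''(r)/\xi_2$. They are independent of the columns, of the corners and of the conditioning variables. So under $\E_2$ each $\hat W_i$ is a bordered block, and its parameters are bounded, continuous functions of $(r,e)$. By Lemma \ref{Ldet}(ii), all moments of $D_1D_2$ are bounded on the domain of integration.

We compute the parameters of $\hat W_1$ at $(r,e)=(0,e_*)$; those of $\hat W_2$ are the same. At $r=0$, the entry $\partial_{\tau_1}\partial_jh(x_1)$ has variance $\xi_2$, covariance $0$ with $\partial_jh(x_1)$, and covariance $\nu$ with $\partial_jh(x_2)$. The corner $\partial_{\tau_1}^2h(x_1)$ has covariance $0$ with $y_1$ and $\nu\mathbf n$ with $y_2$. The pair $(g_1,g_2)$ is independent of $(y_1,y_2)$ and is conditioned to vanish. Thus
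$$\bar d=\frac{\nu(\beta+2w)}{\sqrt{\xi_2}},\qquad\alpha=1-\frac{\nu^2}{\xi_1\xi_2},\qquad S_v=1-t(s+t)+st^3=(1-st)(1-t^2).$$
Now fix $a_i$, $b_i$ and $\sqrt N\,r$. By Lemma \ref{Lclt}, the limiting covariance of $X_v(W_1)$ and $X_v(W_2)$ is $-2\log(1-v^2\nu/\xi_2)=-2\log(1-t^2)$. Lemmas \ref{Lschur} and \ref{Ldet}(i) then give
$$\E_2[D_1D_2]\to\frac{S_v^2}{(1-t^2)^2}\,\bar D(b_1)\bar D(b_2)=(1-st)^2\,\bar D(b_1)\bar D(b_2).$$

\smallskip
\emph{Conclusion.} We apply dominated convergence in (\ref{KR2}), in the variable $\sqrt N\,r$. By (\ref{cstar}) and (\ref{KN}), $\iota^2$ times (\ref{KR2}) converges to
$$\mu(f)^2\,\frac{(1-st)^2}{\sqrt{\kappa(1-s^2t^2)}}=\mu(f)^2\,\frac{1-st}{\sqrt{(1-s^2)(1-t^2)}}=e^{\sigma^2}\mu(f)^2 .$$
Together with (\ref{pairs}) and Proposition \ref{Pmean}, this proves (\ref{three3}). \qed

\subsection{Perturbation of the disorder (Proof of Proposition \ref{Pnoise})}

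The number $n$ is tight by Proposition \ref{Pmean}. Proposition \ref{Pgood} holds for every $\eps$. Hence w.h.p.\ $M_i:=M(x_i)\succeq c_0I$ for all $i\le n$, and
\begin{equation}\label{orth}
\max_{i\le n}|N^{-1}\tr M_i^{-1}-1|=o_P(1),\qquad\max_{i\ne j}|\langle x_i,x_j\rangle|=o_P(1).
\end{equation}
Write $H_N^T=N\sqrt{1-T/N}\,(h+\eta h')$, with $h'=H_N'/N$ and $\eta=\sqrt{T/(N-T)}$. Let $p_i$ be the tangential gradient of $h'$ at $x_i$. By (T2), in normal coordinates $y$ around $x_i$, the function $h+\eta h'$ equals w.h.p.
$$h(x_i)+\eta h'(x_i)+\eta\langle p_i,y\rangle-\frac1{2w}\langle y,M_iy\rangle+O(|y|^3+\eta|y|^2),$$
and $|p_i|\le C$. If $C_1$ is large enough, its maximum over the ball $|y|\le C_1\eta$ is attained in the interior. This gives a local maximum $x_i^T$, with value
$$h(x_i)+\eta h'(x_i)+\frac{w\eta^2}2\langle p_i,M_i^{-1}p_i\rangle+O(\eta^3).$$
By (\ref{orth}), w.h.p.\ no two of these points are equal or antipodal.

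Given $H_N$, the vector $p_i$ is $\mathcal N(0,\xi_1I/N)$, so $\langle p_i,M_i^{-1}p_i\rangle=\xi_1+o_P(1)$. Since $h(x_i)\to E_*=\beta\xi_0+w\xi_1$, we arrive at
$$H_N^T(x_i^T)=H_N(x_i)+N\eta\,h'(x_i)-\tfrac12\beta T\xi_0+o_P(1).$$
Given $H_N$, the vector $(N\eta\,h'(x_i))_{i\le n}$ is centred Gaussian with covariance matrix $\mathcal C=(N\eta^2\xi(\langle x_i,x_j\rangle))_{i,j}$. It can therefore be written as $\mathcal C^{1/2}(G_1,\dots,G_n)^T$, where the $G_i$ are i.i.d.\ standard Gaussian variables independent of $H_N$. By (\ref{orth}), $\mathcal C=T\xi_0I+o_P(1)$, and it suffices to take $\Delta_i=\sqrt{T\xi_0}\,G_i-\beta T\xi_0/2$. \qed

\section{Further Result: mixtures satisfying condition (\ref{A})}\label{Sfurther}

Convexity of $(\xi'')^{-1/2}$ is a classical criterion for one-step symmetry breaking \cite{Ta}. Its strict version also rules out marginality.

\begin{prop}
If $(\xi'')^{-1/2}$ is strictly convex on $(0,1]$, then (\ref{A}) holds. This is the case whenever $\xi''$ is log-concave, and in particular for $\xi(q)=\gamma_p^2q^p+\gamma_{p+1}^2q^{p+1}$ with $p\ge2$ and $\gamma_p,\gamma_{p+1}>0$.
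\end{prop}

\begin{proof}
Let $F=\Xi-\xi$ and $\phi(q)=w+\beta(1-q)$. Since $\Xi''=\phi^{-2}$, the function $F''$ has the sign of the strictly convex function $(\xi'')^{-1/2}-\phi$. As $F$ has double zeros at $0$ and $1$, Rolle's theorem gives two zeros $q_1<q_2$ of $F''$ in $(0,1)$. Hence $F''>0$ on $[0,q_1)\cup(q_2,1]$ and $F''<0$ on $(q_1,q_2)$. It follows that $F>0$ on $(0,q_1]\cup[q_2,1)$, and by concavity also on $(q_1,q_2)$. Together with $F''(0)>0$ and $F''(1)>0$, this is (\ref{A}).

If $\log\xi''$ is concave, then $\exp(-\frac12\log\xi'')$ is strictly convex, because $\xi''$ is strictly increasing for a mixed model. In the last example $\xi''$ is a product of affine functions that are positive on $(0,1]$, so it is log-concave.
\end{proof}

Thus the ground state of every $3+4$ spin model is asymptotically Gumbel. That of every $2+3$ spin model is asymptotically the sum of a Gumbel variable and an independent, nondegenerate Gaussian variable.

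\section{Technical tools}\label{Stools}

We state here the known results used above.

\smallskip\noindent\textbf{(T1) Kac-Rice formula} (\cite{AW}, Chapter 6). Almost surely the critical points of $h$ on $S^{N-1}$ are nondegenerate. Let $\nabla_S$ denote the spherical gradient and $p_x$ the density of $\nabla_Sh(x)$. Then
$$\E\sum_{\nabla_Sh(x)=0}\Phi(x,h)=\int_{S^{N-1}}p_x(0)\,\E\big[\,|\det\nabla_S^2h(x)|\,\Phi(x,h)\bigm|\nabla_Sh(x)=0\big]\,dx .$$
Both sides define finite measures in $(x,h)$, so the formula extends from bounded continuous $\Phi$ to all measurable $\Phi\ge0$. The analogous formula holds for pairs of critical points, on any set of pairs where the two gradients are jointly nondegenerate.

\smallskip\noindent\textbf{(T2) Derivative bounds} (\cite{BSZ}, Appendix C). There is $C=C(\xi)$ such that, w.h.p., the derivatives of $h$ of order at most three have operator norm at most $C$ on the unit ball.

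\smallskip\noindent\textbf{(T3) Zero-temperature formula} (\cite{CS}, Theorem 1; \cite{JT}). Let $\zeta(\tau)=\sum_{p\ge1}\zeta_p\tau^p$, with $\zeta_p\ge0$ and $\zeta(2)<\infty$. The maximum over $S^{N-1}$ of the centred Gaussian field with covariance $\zeta(\langle y,y'\rangle)/N$ converges in probability to
$$\inf_\varphi\ \frac12\Big(\zeta'(0)\varphi(0)+\int_0^1\Big(\zeta''\varphi+\frac1\varphi\Big)d\tau\Big),$$
where $\varphi$ ranges over the positive, continuous, nonincreasing, concave functions on $[0,1]$. In the references the linear term is a deterministic field of strength $\sqrt{\zeta'(0)}$. This is equivalent, by rotation invariance and the law of large numbers.

\smallskip\noindent\textbf{(T4) GOE matrices.} In probability, the empirical spectral measure of a GOE block converges to the semicircle law $\mu_{sc}$, and its extreme eigenvalues converge to $\pm2$ \cite{AGZ}. If $W$ has size $N$, and $\phi$ is smooth, Lipschitz and analytic near $[-2,2]$, then (\cite{Jo}, \cite{BY})
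$$\E\tr\phi(W)-N\int\phi\,d\mu_{sc}\to\frac{\phi(2)+\phi(-2)}4-\frac1{2\pi}\int_{-2}^2\frac{\phi(\lambda)\,d\lambda}{\sqrt{4-\lambda^2}} .$$
If the correlation of two GOE blocks $W,W'$ tends to $\rho$, and $\phi,\psi$ are bounded and continuous, then in probability
$$\frac1N\tr\big(\phi(W)\psi(W')\big)\to\sum_{n\ge0}\rho^n\int\phi\,U_n\,d\mu_{sc}\int\psi\,U_n\,d\mu_{sc}.$$
This is Voiculescu's asymptotic freeness theorem (\cite{AGZ}, Section 5.4), combined with the free Mehler formula \cite{Bi}.

\smallskip\noindent\textbf{(T5) Stein-Malliavin criterion} (\cite{NP}, Theorem 6.1.2; for linear statistics of random matrices see also \cite{Ch}). Let $F_1,\dots,F_m$ be smooth Lipschitz functions of a standard Gaussian vector $g$, all depending on $N$. Let $g'$ be an independent copy of $g$, let $\E'$ denote expectation over $g'$, and put
$$\Gamma_{ij}=\int_0^1\E'\big\langle\nabla F_i(g),\nabla F_j(\tau g+\sqrt{1-\tau^2}\,g')\big\rangle\,d\tau .$$
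If each $\Gamma_{ij}$ converges in $L^2$ to a constant $c_{ij}$, then $(F_i-\E F_i)_{i\le m}\to_d\mathcal N(0,(c_{ij}))$.

\end{document}
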